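\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newenvironment{pf}{\begin{trivlist}\item\noindent{\sc Proof. }}
{{\hfill $\Box$}\end{trivlist}}
\newenvironment{pfof}[1]{\begin{trivlist}\item\noindent{\sc Proof of\ #1. }}
{{\hfill $\Box$}\end{trivlist}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\prob}{{\mathbf P}}
\newcommand{\expe}{{\mathbf E}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\ind}{{\mathbf 1}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cB}{{\mathcal B}}

\begin{document}

\title{Critical Lengths of Modified Bootstrap Percolation in Successive Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L_d$ be the side length at which a $d$-dimensional cube becomes likely to fill under modified bootstrap percolation with initial density $p$. Holroyd showed that $L_d$ is a tower of $d-1$ exponentials with $(\pi^2/6+o(1))/p$ at the top. We find the sharp constants at the next two levels of the tower: as $p\to0$,
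$$\log L_3\sim\Gamma(\tfrac32)\zeta(\tfrac32)\,L_2,\qquad
\log L_4\sim\Gamma(\tfrac43)\zeta(\tfrac43)\,L_3,$$
and both relations lift to all higher dimensions. In three dimensions we also prove that a cube of side $xL_3$ fills with limiting probability $1-e^{-x^3}$, and we bound the width of the critical window with the best possible constant.
\end{abstract}

\section{Introduction}

Points of $\Z^d$ are called {\bf sites}. A set of sites is {\bf closed} if it contains every site that has a neighbour in the set in each of the $d$ coordinate directions. The smallest closed set containing $W$ is denoted $\langle W\rangle$. It is the outcome of {\bf modified bootstrap percolation} started from $W$. Under $\prob=\prob_p$, sites are {\bf occupied} independently with probability $p$, and $X$ is the set of occupied sites. A box $B$ is {\bf internally spanned} ({\bf i.s.}) if $\langle X\cap B\rangle\supseteq B$. Write $I^d(L)=I^d(L,p)$ for the probability that $Q^d(L):=\{1,\ldots,L\}^d$ is i.s., and $\exp^j,\log^j$ for the $j$-fold iterates of $\exp,\log$.

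Holroyd \cite{h03,h06} proved that for $d\ge2$ and $\epsilon>0$, with $\lambda=\pi^2/6$,
\begin{equation}\label{hol}
I^d\Big(\exp^{d-1}\frac{\lambda+\epsilon}p\Big)\to1
\quad\text{and}\quad
I^d\Big(\exp^{d-1}\frac{\lambda-\epsilon}p\Big)\to0
\qquad\text{as }p\to0.
\end{equation}
To refine this, define the {\bf critical length} and a sequence of constants by
$$L_d=L_d(p):=\min\{L: I^d(L,p)\ge1-e^{-1}\},\qquad
\lambda_d:=\Gamma\Big(\frac d{d-1}\Big)\zeta\Big(\frac d{d-1}\Big).$$
Thus $\lambda_2=\lambda$, $\lambda_3=2.315\ldots$ and $\lambda_4=3.215\ldots$. Since $L_1\sim1/p$, statement (\ref{hol}) is what the following theorem would say for $k=1$.

\begin{thm}\label{main}
Let $k\in\{2,3\}$, $d>k$ and $0<\epsilon<1$. As $p\to0$,
\begin{itemize}
\item[\rm(i)] $I^d\big(\exp^{d-k}[(\lambda_{k+1}+\epsilon)L_k],\,p\big)\to1$;
\item[\rm(ii)] $I^d\big(\exp^{d-k}[(\lambda_{k+1}-\epsilon)L_k],\,p\big)\to0$.
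\end{itemize}
\end{thm}

In three dimensions we can also describe the transition itself.

\begin{thm}\label{law}
For $k\in\{2,3\}$, as $p\to0$,
$$\sup_{L\ge1}\Big|I^k(L,p)-\big(1-e^{-(L/L_k)^k}\big)\Big|\to0.$$
\end{thm}

\begin{thm}\label{window}
Define $p_\alpha(L)$ by $I^3(L,p_\alpha(L))=\alpha$. For $0<\alpha<\beta<1$,
$$\limsup_{L\to\infty}\;\big(p_\beta(L)-p_\alpha(L)\big)\log L\,(\log\log L)^2
=\frac{\pi^2}{18}\log\frac{\log(1-\beta)}{\log(1-\alpha)}.$$
\end{thm}

\subsubsection*{Remarks}

The bounds (\ref{hol}) locate $\log^{d-1}L_d$ to within $o(1/p)$. The proof of Theorem \ref{main} with $k=2$ gives
\begin{equation}\label{shift}
\log^{d-1}L_d=\log L_2+\log\lambda_3+o(1)\qquad\text{for every }d\ge3.
\end{equation}
For $d\ge4$, the case $k=3$ is finer by one more exponential. Holroyd \cite{h06} asked for the corrections to (\ref{hol}). By (\ref{shift}), every unbounded correction term is the same in all dimensions. In the plane such terms were studied in \cite{gh,hart}. Most recently Hartarsky, Maura and Teixeira \cite{hmt} showed that the logarithm of the planar infection time, a close relative of $L_2$, is
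$\lambda/p-\frac12\sqrt{2+\sqrt2}\,p^{-1/2}\log(1/p)+O(p^{-1/2})$. We do not use these results.

For the standard rule, under which any $d$ active neighbours suffice, the height of the tower was found in \cite{al,cc,cm}. The analogue of (\ref{hol}) was proved in \cite{h03,bbm,bbdm}, and a one-sided second-order bound in \cite{uzz}. In three or more dimensions all of these results concern the top level of the tower. Balogh and Bollob\'as \cite{bb} bounded critical windows by means of a general sharp-threshold theorem. The planar case of Theorem \ref{law} is elementary, and expresses the picture of independent nuclei due to Aizenman and Lebowitz \cite{al}. We know of no earlier limit law of this kind for a model with a doubly exponential critical length.

One would like Theorems \ref{main} and \ref{law} for every $k$. We prove both for every $k\ge2$ that has the {\em filling property} of Section \ref{sec-cl}, but we can establish that property only for $k=2,3$. We also do not prove that the upper limit in Theorem \ref{window} is a limit.

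\subsubsection*{Proof outline}

Let $d=k+1$. An active cube of side $xL_k$ gains a layer if the adjacent face is i.s., which by Theorem \ref{law} has probability about $1-e^{-x^k}$. Put
$$g(z):=-\log(1-e^{-z}),\qquad\text{so that}\qquad
\int_0^\infty g(x^k)\,dx=\lambda_{k+1}$$
(expand the logarithm). Multiplying over all layers in all $d$ directions, we find one nucleus per volume $\exp(d\lambda_dL_k)$. This gives Theorem \ref{main}(i).

For (ii) we start from the slice method of Cerf and Cirillo \cite{cc}, in the form used in \cite{h06}. That method needs slices containing a $k$-dimensional nucleus to be rare, whereas at scale $L_k$ they are common. We therefore follow the coordinate projections of the growing set. We show that almost every slice acquires a nucleus, inside the product of the current projections, soon after it is reached. The resulting cost is a line integral of the type studied in \cite{h03,bbm}, and cubes minimize it.

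The two bounds match only if a large connected active set in dimension $k$ nearly always goes on to fill its surroundings. This is the filling property. It is easy for $k=2$, where connected closed sets are rectangles. For $k=3$ there is no such description. We show that planting a small occupied cube at a typical point of a large active set makes it fill. An inequality in the spirit of \cite{akn,os} then shows that such a set is unlikely to have avoided filling. Theorem \ref{window} is obtained by counting the surplus planar nuclei in a three-dimensional nucleus.

\subsubsection*{Notation and conventions}

Distances and diameters are taken in the $\ell^\infty$ norm, while adjacency and connectedness refer to nearest neighbours. A {\bf slice} of $\Z^d$ is a hyperplane $\{x:x_i=u\}$. Within a slice we always use the $(d-1)$-dimensional rule. The {\bf faces} of a box are the $2d$ layers of outside sites adjacent to it. Segments and rectangles are parallel to the axes.

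Asymptotic notation refers to $p\to0$, and inequalities are asserted for small $p$. The letters $c,C$ denote positive constants independent of $p$. We omit the rounding of large lengths to integers. The Harris and BK inequalities can be found in \cite{g}. Besides (\ref{hol}), we quote two results from \cite{h06}, the second of which goes back to \cite{al}.
\begin{itemize}
\item[(A)] For $d\ge3$ there is $\gamma>0$ such that, if $Q$ is a cube of side $\exp^{d-2}(1/p)$ and $x,y\in Q$, then $x$ and $y$ lie in the same component of $\langle X\cap Q\rangle$ with probability at most $p^{\gamma(\|x-y\|_\infty+1)}$.
\item[(B)] For $d\ge1$ there are $c_d<1$ and $C$ such that $I^d(b)\ge c_d$ implies $I^d(j)\ge1-Ce^{-j/b}$ for all $j\ge b$.
\end{itemize}

\section{Clusters and Seeds}\label{sec-cl}

An active box absorbs any face that is i.s. Hence, for a box $Q\subset\Z^d$:
\begin{itemize}
\item[(G)] if $\langle X\cap Q\rangle$ contains a cube of side $j$, and all $(d-1)$-dimensional cubes of side $j$ in $Q$ are i.s., then $Q$ is i.s.
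\end{itemize}
Let $J^d(j)$ be the least probability of being i.s.\ among boxes with all sides in $\{j,j+1\}$. Building cubes one face at a time gives the first inequality below, and the Harris inequality gives the second:
\begin{equation}\label{grow}
\inf_m I^{d}(m)\ge p\prod_{j\ge1}J^{d-1}(j)^{d},\qquad J^d(j)\ge I^d(j)^{2^d}.
\end{equation}
In particular $\inf_mI^2(m)\ge pe^{-2\lambda/p}$.

A finite connected set $K\subset\Z^d$ is a {\bf cluster} if its sites can be listed so that each is either occupied or has an earlier neighbour in every coordinate direction. Clusters need not be closed. We fix such a list and write $K_t$ for its first $t$ sites. Clearly $K\subseteq\langle X\cap K\rangle$. Internally spanned boxes, components of $K_t$, and components of finite unions of clusters are all clusters. If $T$ is a slice, the components of $K_t\cap T$ are clusters of $T$.

An {\bf $a$-cluster} is a cluster with diameter in $[a,2a]$. If the components of a set have diameter less than $a$, then after adding one site they have diameter at most $2a$. So, as in \cite{al}, every cluster of diameter at least $a$ contains an $a$-cluster. Define
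\begin{align*}
\pi_d(a)&:=\prob(0\text{ lies in an $a$-cluster}),\\
\chi_d(a)&:=\sum_{y\in\Z^d}\prob(\text{some cluster of diameter at most $a$ contains $0$ and $y$}).
\end{align*}
Note that $I^d(j)\le\chi_d(a)$ for $j\le a$.

A {\bf weak cluster} of $\Z^3$ is defined like a cluster, except that earlier neighbours in two directions suffice. Clusters of planes are weak clusters. The first site of a weak cluster in any slice is occupied. So for $0\le j\le2p^{-1/3}$, a given site lies in a weak cluster of diameter $j$ with probability at most
\begin{equation}\label{weak}
3(j+1)\big[(2j+1)^2p\big]^{j+1}\le p^{(j+1)/4}.
\end{equation}

\begin{lemma}\label{sub}
If $d\ge3$ and $1\le a\le\exp^{d-2}(p^{-1/2})$ then $\pi_d(a)\le p^{ca}$. If $d\ge2$ and $a\le\exp^{d-1}(p^{-1/4})$ then $\chi_d(a)=o(1)$.
\end{lemma}

\begin{pf}
By (A), $\pi_d(a)\le(4a+1)^dp^{\gamma a/2}$, which gives the first claim. For the second, let $b=p^{-1/3}$ if $d=2$, and $b=\exp^{d-2}(p^{-1/2})$ otherwise. Clusters of diameter less than $b$ contribute $o(1)$, by (\ref{weak}) or (A). The others contribute at most $(2a+1)^{2d}\pi_d(b)\le(2a+1)^{2d}p^{cb}=o(1)$.
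\end{pf}

An {\bf $a$-chain} in $\Z^d$ is a sequence of disjoint sets, consecutive ones within distance $2$, each of which is a cluster of diameter at most $a$ of a slice perpendicular to one given axis. As in \cite{h06}, we sum over an entry and an exit site in each set and apply the BK inequality, to get
\begin{equation}\label{chain}
\prob(\text{an $a$-chain of length $r$ starts at a given site})\le\big(5^d\chi_{d-1}(a)\big)^r.
\end{equation}
Suppose a component of $K_t$ crosses $r$ consecutive slices, and in each of them the components of $K_t$ have diameter at most $a$. Following a crossing path and erasing loops, we find an $a$-chain of length $r$ in those slices.

Now fix $k\ge2$ and put
$$n:=\exp^{k-1}(p^{-1/5}),\qquad \ell:=n\sqrt{\log(1/p)}.$$
A {\bf seed} is an $n$-cluster of $\Z^k$, or of a slice of $\Z^{k+1}$. Define $\sigma$ and $\rho$ by
$$\prob\big(Q^k(\ell)\text{ contains a seed}\big)=\sigma=1-e^{-\rho\ell^k}.$$
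Since $Q^k(\ell)$ contains $c(\ell/n)^k$ disjoint cubes of side $5n$, independence gives
\begin{equation}\label{meet}
\prob\big(Q^k(n)\text{ meets a seed}\big)\le C\rho n^k.
\end{equation}
Let $Q'\subset Q$ be concentric cubes in $\Z^k$ of sides $\ell$ and $\ell+2n$. We say that $k$ has the {\bf filling property} if
$$\prob\big(Q'\text{ contains a $\sqrt n$-cluster, and $Q$ is not i.s.}\big)=o\big(I^k(\ell+2n)\big).$$

\begin{thm}\label{fill}
The dimensions $k=2$ and $k=3$ have the filling property.
\end{thm}

\begin{pfof}{Theorem \ref{fill} (case $k=2$)}
The component of $\langle X\cap Q\rangle$ containing the cluster is a rectangle with a side of length at least $\sqrt n$. It equals $Q$ unless some segment of $\sqrt n$ sites in $Q$ is unoccupied. This has probability at most $C\ell^2e^{-p\sqrt n}=o(pe^{-2\lambda/p})$.
\end{pfof}

{\em From here to the end of Section \ref{sec-up}, $k\ge2$ is any dimension with the filling property.} The case $k=3$ of Theorem \ref{fill} is proved in Section \ref{sec-fill}, using the intervening results only for $k=2$.

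\begin{lemma}\label{box}
Uniformly in $j\ge n^2$ we have $J^k(j)\sim I^k(j)\sim1-e^{-\rho j^k}$.
\end{lemma}

\begin{pf}
The filling property and Lemma \ref{sub} give $\sigma\le(1+o(1))I^k(\ell+2n)=o(1)$, so $\sigma\sim\rho\ell^k$. Let $B$ be a box with sides in $\{j,j+1\}$. There are $(1+o(1))(j/\ell)^k$ cubes of side $\ell$ such that every seed in $B$ lies in one of them. By the Harris inequality,
$$\prob(B\text{ is i.s.})\le1-e^{-(1+o(1))\rho j^k}.$$
Let $j_1=\exp^{k-1}(2/p)$. By (\ref{hol}) and (B), $I^k(j)\to1$ uniformly in $j\ge j_1$. Hence $\rho j_1^k\to\infty$, and by (\ref{grow}) the lemma holds for $j\ge j_1$.

Let $j\le j_1$. Then $B$ contains $(1-o(1))(j/\ell)^k$ disjoint cubes of side $\ell+2n$, each i.s.\ with probability at least $(1-o(1))\rho\ell^k$. Also $1-I^{k-1}(n)\le e^{-\sqrt n}$, directly if $k=2$, and by (\ref{hol}) and (B) otherwise. So by (G),
$$\prob(B\text{ is i.s.})\ge1-e^{-(1-o(1))\rho j^k}-Cj_1^ke^{-\sqrt n}.$$
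The last term is $o(j_1^{-k})$, and therefore $o(\rho)$.
\end{pf}

\begin{pfof}{Theorem \ref{law}}
Lemma \ref{sub} gives $I^k(j)=o(1)$ uniformly in $j\le n^2$. Together with Lemma \ref{box}, this yields $L_k\sim\rho^{-1/k}$ and the theorem.
\end{pfof}

By (\ref{hol}) it follows that $\log^{k-1}L_k\sim\lambda/p$. Thus $\ell=L_k^{o(1)}$, while $n$ exceeds every fixed power of $\log L_k$. For $d>k$ and $t>0$ we write
$$M_d(t):=\exp^{d-k}(tL_k).$$

\section{Lower Bound}

\begin{lemma}\label{low}
For $d=k+1$ we have $\inf_mI^d(m)\ge\exp[-(d\lambda_d+o(1))L_k]$.
\end{lemma}

\begin{pf}
By (\ref{grow}) it suffices to bound $\sum_j-\log J^k(j)$. Let $\kappa$ be a large constant. The terms with $j<n^2$ sum to $o(L_k)$, because $J^k(j)\ge p^{(j+1)^k}$. For $n^2\le j\le\kappa L_k$, the $j$th term is $g(\rho j^k)+o(1)$ by Lemma \ref{box}. As $g$ is decreasing, these terms sum to at most $(\lambda_d+o(1))L_k$. By (B) with $b=CL_k$, the remaining terms sum to at most $Ce^{-c\kappa}L_k$. Now let $\kappa\to\infty$.
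\end{pf}

\begin{pfof}{Theorem \ref{main}(i)}
We show by induction on $d>k$ that for all $t>\lambda_{k+1}$,
$$\text{(a)}\quad\inf_mI^d(m)\ge M_d(t)^{-d},\qquad\qquad\text{(b)}\quad I^d(M_d(t))\to1.$$
Lemma \ref{low} gives (a) for $d=k+1$. Let $\lambda_{k+1}<t'<t$.

To deduce (b), put $M=M_d(t)$ and $j=(\log M)^3$. There is $b\le C\log M$ with $I^{d-1}(b)\ge c_{d-1}$, by Lemma \ref{box} or by (b) in dimension $d-1$. So by (B), with probability tending to $1$, all $(d-1)$-dimensional cubes of side $j$ in $Q^d(M)$ are i.s. Since $(M/j)^dM_d(t')^{-d}\to\infty$, (a) shows that with probability tending to $1$ some $d$-dimensional cube of side $j$ in $Q^d(M)$ is i.s. Now apply (G).

Finally let $M'=M_d(t')$. By (a), (b) and (B), $\sum_j-\log I^d(j)\le CM'\log M'=o(M_d(t))$. Hence (\ref{grow}) gives (a) in dimension $d+1$.
\end{pfof}

\section{Upper Bound}\label{sec-up}

Write $L=L_k$. Except in the proof of Theorem \ref{main}(ii), let $d=k+1$. Partition $\Z^d$ into a grid of cubes of side $\ell$, called {\bf cells}. A {\bf tile} is a nonempty intersection of a cell with a slice. It is {\bf seeded} if it contains a seed of that slice. A {\bf region} is a union of tiles of one slice, and a {\bf plan} is a family of disjoint regions from distinct slices. A plan $\cF$ is {\bf realized} if each of its regions has a seeded tile. This has probability exactly $\exp[-\sum_{U\in\cF}g(\rho|U|)]$.

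\begin{thm}\label{plans}
Let $\kappa$ be a sufficiently large constant, and let $Q$ be a cube of side $5\kappa L$ made of cells. There is a non-random set of at most $\exp(\kappa^{-10}L)$ plans in $Q$ with the following properties.
\begin{itemize}
\item[\rm(i)] For each of these plans $\cF$ and each $\tau\in[\frac12,1]$,
$$\sum_{U\in\cF}g(\tau\rho|U|)\ge\big(\tau^{-1/k}d\lambda_d-\kappa^{-10}\big)L.$$
\item[\rm(ii)] The probability that $Q$ contains a $\kappa L$-cluster but none of the plans is realized is at most $e^{-2d\lambda_dL}$.
\end{itemize}
\end{thm}

Values $\tau<1$ are needed only in Section \ref{sec-win}. Taking $\tau=1$ gives
\begin{equation}\label{nuc}
\pi_{k+1}(\kappa L)\le2\exp\big[-\big((k+1)\lambda_{k+1}-2\kappa^{-10}\big)L\big].
\end{equation}

\begin{pfof}{Theorem \ref{main}(ii)}
We claim that for every $d>k$ and $0<t<\lambda_{k+1}$ there is $a\le\exp^{d-1}(p^{-1/4})$ with $\pi_d(a)\le M_d(t)^{-d}$. Since $I^d(j)\le\chi_d(a)+j^d\pi_d(a)$ and $t$ is arbitrary, it will follow that $I^d(j)\to0$ uniformly in $j\le M_d(\lambda_{k+1}-\epsilon)$.

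For $d=k+1$ the claim follows from (\ref{nuc}). Assume it for $d$, and let $t<t'<t''<\lambda_{k+1}$. Choose $a$ for $t''$, and put $m=M_d(t')$ and $r=(\log m)^2$. An $m$-cluster of $\Z^{d+1}$ containing $0$ stays within distance $2m$ of $0$. It crosses the first $m/2$ slices along one of the $2(d+1)$ half-axes. Divide these slices into groups of $r$. Within distance $2m$ of $0$, each group contains either an $a$-cluster of a slice or an $a$-chain of length $r$. These events are independent for different groups. By Lemma \ref{sub} and (\ref{chain}), each has probability at most
$$r(4m+1)^d\big(M_d(t'')^{-d}+2^{-r}\big)=o(1).$$
Hence $\pi_{d+1}(m)\le Ce^{-m/(2r)}\le M_{d+1}(t)^{-(d+1)}$. Also $m\le\exp^d(p^{-1/4})$, so the claim holds for $d+1$.
\end{pfof}

The proof of Theorem \ref{plans} uses two lemmas. Let $K\subseteq Q$ be a cluster. A component of $K_t$ is {\bf large} if its diameter is at least $n$. Let $A_i(t)$ be the set of $i$th coordinates of sites in large components. A slice $T$ is {\bf live} at time $t$ if $K_t\cap T$ has a component of diameter at least $n$. A live slice has a seed contained in $\prod_iA_i(t)$. Call an event {\bf negligible} if its probability is at most $e^{-CL}$ for every fixed $C$.

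\begin{lemma}\label{live}
Fix $\eta>0$. Outside a negligible event, the following hold for every cluster $K\subseteq Q$, every $t$ and every $i$. The set $A_i(t)$ is a union of at most $\eta L/\ell$ intervals, and the slice $\{x_i=u\}$ is live at time $t$ for all but $7\eta L$ values $u\in A_i(t)$.
\end{lemma}

\begin{pf}
By Lemma \ref{sub} and the BK inequality, $Q$ contains $\eta L/\ell$ disjoint $n$-clusters with probability at most $(|Q|p^{cn})^{\eta L/\ell}$, which is negligible. So we may assume that there are never more than $\eta L/\ell$ large components. This gives the first assertion.

Fix $i$ and consider slices perpendicular to the $i$th axis. Call such a slice $T$ a {\bf starter} if it has a seed $S\subseteq Q$ each of whose sites is either occupied, or adjacent to a cluster of diameter less than $n$ of a neighbouring slice. We claim that
\begin{equation}\label{starter}
\prob(T\text{ is a starter})\le L^{-k+o(1)}.
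\end{equation}
By (\ref{meet}) and the filling property, both $\pi_k(n)$ and $\pi_k(\sqrt n)$ are at most $C\rho\ell^k=L^{-k+o(1)}$. Parallel slices are independent. So the probability that a seed of $T$ in $Q$ is within distance $n$ of a $\sqrt n$-cluster of a neighbouring slice is at most $L^{-k+o(1)}$.

Suppose that this does not happen and that $T$ is a starter. In each neighbouring slice take the union of the clusters in the definition. Its components are clusters of diameter less than $\sqrt n$. Add to these the occupied sites of $S$, as singletons. Following a path across $S$ and erasing loops, we obtain from these disjoint sets an $n$-chain of length $\sqrt n/2$. By (\ref{chain}) this has probability at most $C|Q|2^{-\sqrt n/2}$, and (\ref{starter}) follows.

Let $\chi=\chi_k(n)$, so that $p\le\chi=o(1)$, and put $r=\log L/\sqrt{\log(1/\chi)}$. Divide the slices into groups of $r$ consecutive ones. A group is {\bf bad} if it contains a starter, or an $n$-chain of length $r$ in $Q$. This has probability at most $rL^{-k+o(1)}+|Q|(5^d\chi)^r\le1/L$, and alternate groups are independent. So more than $\eta L/r$ groups are bad with probability at most $2^{CL/r}L^{-\eta L/(2r)}$. This is negligible, since $r=o(\log L)$. Assume that it does not occur.

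Consider a maximal run of consecutive slices that are live at time $t$. When the first of them became live, neither of its neighbours was live. Every unoccupied site of its seed has an earlier neighbour in direction $i$, so that slice is a starter. Hence every run meets a bad group.

Now take a group that is not bad and is crossed by a large component of $K_t$. It has no $n$-chain of length $r$, so it contains a live slice. If it also contains a slice that is not live, then it contains an end of a run. This run reaches a bad group, and so includes the first or last slice of that bad group. There are therefore at most four such groups for each bad group. Finally, each large component meets at most two groups without crossing them. So the number of exceptional $u$ is at most $5\eta L+2r\eta L/\ell\le7\eta L$.
\end{pf}

The next lemma is a version of the fact that the diagonal is the cheapest path; compare \cite{h03,bbm}.

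\begin{lemma}\label{var}
For every sufficiently large $\kappa$ there is $\theta\in(0,1)$ with the following property. Let $h(z)=g(z+\theta)$. If $0=x^0\le x^1\le\cdots\le x^N$ coordinatewise in ${\mathbb R}^d$, and $\max_ix^N_i\ge\kappa/2$, then
$$\sum_{s=1}^N\sum_{i=1}^d(x_i^s-x_i^{s-1})\,h\Big(\prod_{j\ne i}x_j^{s-1}\Big)\ge d\lambda_d-\tfrac14\kappa^{-10}.$$
\end{lemma}

\begin{pf}
Consider the locally Lipschitz function
$$\Phi(x):=\sum_i\int_0^{x_i}h\Big(\prod_{j\ne i}(x_j\wedge t)\Big)dt.$$
Write $P_{il}(t)=\prod_{j\ne i,l}(x_j\wedge t)$. Where the coordinates of $x$ are distinct,
$$\partial_i\Phi(x)=h\Big(\prod_{j\ne i}(x_j\wedge x_i)\Big)
+\sum_{l:\,x_l>x_i}\int_{x_i}^{x_l}P_{il}(t)\,h'\big(x_iP_{il}(t)\big)dt.$$
As $h$ is convex, replacing $h'(x_iP_{il})$ by $h'(tP_{il})$ can only increase this. The sum then becomes $\int_{x_i}^\infty\frac d{dt}h(\prod_{j\ne i}(x_j\wedge t))\,dt$. Therefore
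\begin{equation}\label{grad}
\partial_i\Phi(x)\le h\Big(\prod_{j\ne i}x_j\Big).
\end{equation}
Since $h$ is decreasing, the sum in the lemma is at least $\Phi(x^N)$.

Let $y\ge\kappa/2$ and $v$ be the largest and smallest coordinates of $x^N$. If $v\le y^{-1/k}$ then
$$\Phi(x^N)\ge\int_0^yh(vt^{k-1})\,dt\ge y^{1/(k^2-k)}g(2)\ge d\lambda_d.$$
Otherwise, apply (\ref{grad}) along the path $(x^N_j\vee t)_j$, $v\le t\le y$, which ends at $(y,\ldots,y)$. This gives
$$\Phi(x^N)\ge d\int_0^yh(t^k)\,dt-k\int_v^\infty g(yt^{k-1})\,dt
\ge d\int_0^{\kappa/2}h(t^k)\,dt-Ce^{-y^{1/k}}.$$
Take $\kappa$ large and then $\theta$ small.
\end{pf}

\begin{pfof}{Theorem \ref{plans}}
After $\kappa$ and $\theta$, we choose small constants $\xi,\delta,\eta$ in that order. A {\bf schedule} is a system of sets
$$\emptyset=A_i^0\subseteq A_i^1\subseteq\cdots\subseteq A_i^N,\qquad i=1,\ldots,d,$$
of $i$th coordinates of $Q$ such that: $N\le11d\kappa/\delta$; each $A_i^s$ is a union of at most $\eta L/\ell$ intervals; $|A_i^s\setminus A_i^{s-1}|\le\delta L$; and $\max_i|A_i^N|\ge\kappa L$. There are $e^{o(L)}$ schedules, because $\log L=o(\ell)$.

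Fix a schedule. A slice $T=\{x_i=u\}$ has {\bf stage} $s$ if $u\in A_i^s\setminus A_i^{s-1}$. For such a slice, let $U_T$ be the union of the tiles of $T$ contained in $\{x:x_j\in A_j^{s-1}\text{ for all }j\ne i\}$. For a site of $U_T$, coordinate $i$ enters the schedule strictly later than all the others. So the regions $U_T$ are disjoint. Our plans are the families obtained from $(U_T)_T$, for some schedule, by omitting at most $2\xi L$ slices. For small $\xi$ there are at most $\exp(\kappa^{-10}L)$ of them.

To prove (i), apply Lemma \ref{var} with $x_i^s=(\tau\rho)^{1/k}|A_i^s|$. We have $\tau\rho|U_T|\le\prod_{j\ne i}x_j^{s-1}$, as well as $h\le g$ and $h\le g(\theta)$. So the sum in (i) is at least
$$(\tau\rho)^{-1/k}\big(d\lambda_d-\tfrac14\kappa^{-10}\big)-2\xi Lg(\theta),$$
which suffices for small $\xi$.

To prove (ii), define the {\bf margin} of a slice $T$ of stage $s$. It consists of the boundary sites of all tiles of $T\cap Q$, together with the tiles of $T$ that meet $\prod_jA_j^s$ but are not in $U_T$. A tile of the latter kind has a side, in some direction $j$, which meets $A_j^s$ and is not contained in $A_j^{s-1}$. The grid intervals with this property have total length at most $(\delta+4\eta)L$. Since $n=o(\ell)$, the margin can be covered by $C_1\delta(L/n)^k$ cubes of side $n$. By (\ref{meet}) it meets a seed with probability at most $C_2\delta$. Here $C_1,C_2$ depend only on $k$ and $\kappa$. Parallel slices are independent. Hence the probability that, for some schedule, more than $\xi L$ margins meet seeds is at most
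$$e^{o(L)}\,d\,2^{5\kappa L}(C_2\delta)^{\xi L/d}\le\tfrac12e^{-2d\lambda_dL},$$
if $\delta$ is small. Exclude this event and that of Lemma \ref{live}.

Let $K\subseteq Q$ be a $\kappa L$-cluster. In one time step $\sum_i|A_i(t)|$ increases by at most $d(2n+1)$. So we can choose times $0=t_0<\cdots<t_N=|K|$ such that the sets $A_i^s=A_i(t_s)$ form a schedule. Omit the slices whose margin meets a seed. For each $s$, also omit the slices of stage $s$ that are not live at time $t_s$. This removes at most $\xi L+7dN\eta L\le2\xi L$ slices. Each remaining slice $T$ of stage $s$ has a seed in $\prod_jA_j^s$ that avoids its margin. That seed lies in a tile of $U_T$, so the resulting plan is realized.
\end{pfof}

\section{Filling in Three Dimensions}\label{sec-fill}

We now work in $\Z^3$, with the scales
$$w:=20p^{-1}\log(1/p),\qquad a:=p^{-3},\qquad m:=p^{-C_0},\qquad R:=e^{10/p},$$
where $C_0$ is a large absolute constant. The main step is Lemma \ref{plant}. We first describe the environment in which it applies.

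A {\bf plate} is an image of $\Lambda_0:=[0,100m]^2\times[-3a,3a]$ under a lattice isometry. Its {\bf core} is the image of the part with $|x_3|\le a$. For a plate $\Lambda$, let $D(\Lambda)$ be the union of the weak clusters contained in $\Lambda$. A site of $\Lambda$ belongs to $D(\Lambda)$ if it is occupied or has neighbours in $D(\Lambda)$ in two directions. The plate is {\bf quiet} if all components of $D(\Lambda)$ have diameter less than $p^{-1/3}$. By (\ref{weak}), this has probability $1-o(1)$.

Let $e$ be one of the twelve edges of a box $B$, and let $T$ be a slice perpendicular to $e$. Use coordinates in which $T=\{x_3=0\}$, $e\subset\{x_1=x_2=1\}$ and $B\subset\{x_1,x_2\ge1\}$. Let
$$\Gamma:=\{x\in\Lambda_0\cap T:\max(x_1,x_2)=w+1\}.$$
We call $T$ {\bf safe} for $e$ if
\begin{itemize}
\item[(S1)] $\Lambda_0$ is quiet and $D(\Lambda_0)\cap\Gamma=\emptyset$; and
\item[(S2)] in the planes $x_1=0$ and $x_2=0$, every segment of $w$ sites within distance $2a$ of the origin contains an occupied site.
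\end{itemize}
A site $z$ is {\bf regular} if the following hold within distance $2R$ of $z$.
\begin{itemize}
\item[(R1)] Every segment of $a$ sites contains an occupied site, and every $a\times R$ rectangle is i.s.
\item[(R2)] Every isometric copy of $[0,100m]^2\times[0,m]$ contains a quiet plate.
\item[(R3)] For every edge $e$ of every box, any $m/2$ consecutive slices crossing $e$ include one that is safe for $e$.
\end{itemize}

\begin{lemma}\label{reg}
If $C_0$ is large enough, a site fails to be regular with probability at most $\exp(-p^{-3/2})$.
\end{lemma}

\begin{pf}
Only $e^{C/p}$ objects are involved, so we may consider them one at a time. A segment in (R1) fails with probability at most $e^{-p^{-2}}$. If no segment fails, then a rectangle is i.s.\ as soon as one of its $R/a$ disjoint squares of side $a$ is. Each square is i.s.\ with probability at least $pe^{-2\lambda/p}$, which is ample. A box in (R2) contains $m/(7a)$ disjoint plates, so it fails with probability at most $2^{-m/(7a)}$.

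For (R3), condition on all sites within distance $100$ of $\Gamma$ being unoccupied. This has probability at least $p^{C_3}$, with $C_3$ independent of $C_0$. The bound (\ref{weak}) still applies, and a weak cluster meeting $\Gamma$ must now have diameter more than $100$. So (S1) fails with conditional probability at most $o(1)+Cwp^{25}=o(1)$. The conditioning affects only boundedly many sites of the two planes in (S2), so (S2) fails with conditional probability at most $Ca^2p^{20}=o(1)$. Thus a slice is safe with probability at least $p^{C_3}/2$. These events are independent for slices $7a$ apart, so $C_0=C_3+6$ suffices.
\end{pf}

\begin{lemma}\label{plant}
Let $z$ be regular, and let $V$ be a finite set containing all sites within distance $3R$ of $z$. Suppose $z$ lies in a cluster $K\subseteq V$ of diameter at least $m$. Let $G$ be a cube of side $300m$ whose central subcube of side $100m$ contains $z$. Then $Y:=\langle(X\cap V)\cup G\rangle$ contains a cube of side $R$.
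\end{lemma}

\begin{pf}
Let $B$ be maximal among boxes with $G\subseteq B\subseteq Y$ and all sides at most $R$. If one side equals $R$, then (R1) lets us extend the other two to $R$, and we are done. So suppose all sides are less than $R$. Then no face of $B$ is contained in $Y$. We shall show that $K$ cannot reach $z$. Let $\bar B$ be the union of $B$ and its faces.

\medskip\noindent{\em Patches.}
Let $F$ be a face. Since $B\subseteq Y$, the set $Y\cap F$ is closed under the planar rule. It also contains $X\cap F$ and $K\cap F$. Its components are rectangles, which we call {\bf patches}. No site of $F$ bordering a patch is occupied. So by (R1), a patch with a side of at least $a$ sites would extend across $F$, and would then equal $F$. Hence patches have both sides less than $a$.

The {\bf rim} of $F$ is its outermost ring of sites. A patch avoiding the rim is a whole component of the intersection of $Y$ with the plane of $F$. This plane misses $G$, so such a patch is a cluster of the plane, and hence a weak cluster.

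\medskip\noindent{\em Cuts and pieces.}
Take any edge $e$ of $B$, and any slice $T$ that is safe for $e$ and crosses it at distance at least $6m$ from both ends. The sites of $B\cap T$ within distance $10m$ of $e$ form a {\bf cut}. At each corner of $B$, the nearest cuts on the three incident edges bound a {\bf corner box}, which we take to include those three bounding layers. Its sides lie between $6m$ and $7m$. Let $B^\circ$ be $B$ with all cuts and corner boxes removed. A site outside $B^\circ$ and adjacent to it lies on a face or a cut. The components of $K_t\cap B^\circ$ are called {\bf pieces}. We prove by induction on $t$ that
\begin{itemize}
\item[(a)] for each cut, with slice $T$, the components of $K_t\cap\bar B\cap T$ that meet the cut have diameter less than $a$;
\item[(b)] all pieces have diameter less than $m$.
\end{itemize}
We use the following principle, which is proved by taking the sites of $U$ in their listed order.
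\begin{itemize}
\item[(P)] Let $T$ be a slice and $U\subseteq K_t\cap T$. Suppose $E\subseteq T$ is closed under the planar rule, and contains $X\cap U$ and all sites of $(K_t\cap T)\setminus U$ adjacent to $U$. Then $U\subseteq E$.
\end{itemize}

\noindent{\em Claim.} Suppose that at time $t$, (a) holds and all pieces have diameter at most $2m$. Let $H\subseteq K_t\cap\bar B$ be a connected set of diameter at most $2m$ that avoids the corner boxes and has extent at least $m$ in direction $i$. Then $H$ comes within distance $3m$ of an edge of $B$ parallel to direction $i$.

\medskip
Suppose not. By (R2) there is a quiet plate $\Lambda$, thin in direction $i$, such that each of its $6a+1$ layers meets $H$ and contains all sites of its slice within distance $3m$ of $H$. We show in turn that three kinds of sites of $K_t$ lie in $D=D(\Lambda)$.

First, take a site on a face, at distance less than $a$ from the core and at most $2m+a$ from $H$. Its patch lies in $\Lambda$ and avoids the two outermost layers at each end. As all layers of $\Lambda$ meet $\bar B$, the face is parallel to direction $i$, and the patch avoids its two ends in that direction. The patch is also far from the edges parallel to direction $i$. So it avoids the rim, and lies in $D$.

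Second, take a site on a cut with slice $T$, in the core and within distance $2m+1$ of $H$. By (a), the face sites in its component of $K_t\cap\bar B\cap T$ are of the first kind. Apply (P) to the rest of this component, with $E=D\cap T$. It follows that the site lies in $D$.

Third, take a site of $H$ that lies in the core and in a piece. Let $T$ be the slice through it perpendicular to direction $i$, and let $U$ be the intersection of the piece with $T$. The other sites of $K_t\cap T$ adjacent to $U$ are of the first or second kind. So $U\subseteq D$ by (P).

Thus every site of $H$ in the core lies in $D$. But $H$ crosses the core and $\Lambda$ is quiet. This contradiction proves the claim.

\medskip\noindent{\em The induction.}
Both statements are trivial for $t=0$. Assume them at time $t$. Let $U'$ be a component of $K_{t+1}\cap\bar B\cap T$ meeting a cut, whose edge is $e$ and whose slice is $T$.

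Suppose $U'$ reaches distance $20m$ from $e$. Then it contains two disjoint connected sets of diameter $m$ whose sites are at distance between $10m$ and $20m$ from $e$. One of them lies in $K_t$. It avoids the corner boxes and has extent $m$ in a direction perpendicular to $e$. All edges in that direction are at distance at least $6m$ from $T$. This contradicts the claim.

So, in the coordinates used to define safety, $U'\subseteq[0,21m]^2\times\{0\}$. Put
$$E:=\big([0,w]^2\times\{0\}\big)\cup\big(D(\Lambda_0)\cap T\big).$$
By (S1), $E$ misses $\Gamma$. A site of $\Gamma$ adjacent to the square therefore has no neighbour in $E$ in the direction along $\Gamma$. It follows that $E$ is closed under the planar rule, and that its components have diameter less than $a$.

Consider a face site of $U'$. If its patch avoids the rim, then it lies in $D(\Lambda_0)$. Otherwise the patch touches the side of the rim next to $e$. The row just above the patch is unoccupied, so by (S2) the patch has width less than $w$, and the site lies in the square. In both cases the site is in $E$. Now (P) gives $U'\subseteq E$, which proves (a) at time $t+1$.

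Pieces at time $t+1$ have diameter at most $2m$. Suppose one has extent at least $m$ in some direction. By the claim, it lies entirely within distance $5m$ of an edge $e$ in that direction. The part of $B^\circ$ within this distance of $e$ lies between the first and last cuts of $e$, and the cuts of $e$ separate it into portions of length at most $m/2$. This is a contradiction, so (b) holds at time $t+1$.

\medskip
Finally take $t=|K|$. The cluster $K$ contains a connected set of diameter $m$ through $z$. This set lies in $G$, at distance more than $90m$ from every edge of $B$, contrary to the claim.
\end{pf}

\begin{pfof}{Theorem \ref{fill} (case $k=3$)}
Now $n=\exp^2(p^{-1/5})$ and $\ell$ are the scales for $k=3$, and $Q'\subset Q$ are as in the filling property. Note that $\ell=e^{o(L_2)}$, and that $\exp(p^{-C})=n^{o(1)}$ for every $C$. Let $I=I^3(\ell+2n)$. Since $3\lambda_3=6.94\ldots$, Lemma \ref{low} gives $I\ge e^{-7L_2}$.

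Partition $\Z^3$ into {\bf blocks} of side $R$. Two blocks are linked if they are within distance $10R$. A block is regular if all its sites are. Let $\cB$ be the event that at least one of the following occurs:
\begin{itemize}
\item $Q'$ contains two disjoint $R$-clusters;
\item some square of side $R$ in $Q$ is not i.s.;
\item there is a family of at least $n^{1/4}$ blocks meeting $Q$, connected by links, of which at least half are not regular.
\end{itemize}
The first has probability at most $(\ell^3\pi_3(\kappa L_2))^2\le e^{-13L_2}$, by the BK inequality and (\ref{nuc}). The second has probability at most $C\ell^3e^{-cR/L_2}$, by (B). For the third, a block is irregular with probability $o(1)$ by Lemma \ref{reg}, and these events have bounded range of dependence on the scale of blocks. At most $C^j$ connected families of size $j$ contain a given block. So the third event has probability at most $C\ell^3e^{-n^{1/4}}$. Altogether $\prob(\cB)\le e^{-12L_2}$.

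Fix $x\in Q'$. Start with the set of sites within distance $3R$ of $x$. Repeatedly add the $3R$-neighbourhoods of all clusters of diameter at least $R$ that lie in $Q'$ and in the current set. The final set $V\subseteq Q$ is an increasing function of $X$. For $S\ge S_0:=\sqrt n$, define the increasing events
\begin{align*}
E_x&:=\{x\text{ lies in an $R$-cluster contained in }Q'\},\\
F_x&:=E_x\cap\{\langle X\cap V\rangle\text{ contains a cube of side }R\},\\
A_{x,S}&:=F_x\cup\big(E_x\cap\{|V|>S\}\big).
\end{align*}
Consider the cubes $G=Q^3(300m)+100my$ with $y\in\Z^3$. They form $27$ tilings of $\Z^3$. Each cube is fully occupied with probability $q=p^{(300m)^3}=n^{-o(1)}$. Write $A=A_{x,S}$, and call $G$ {\bf pivotal} if $A$ fails for $X$ but holds for $X\cup G$.

On $A_{x,S/2}\setminus(A\cup\cB)$, where $S\ge2S_0$, there are at least $cS/R^3$ pivotal cubes. Indeed, consider the blocks that meet clusters of diameter at least $R$ in $V\cap Q'$. They are connected by links, and there are at least $c|V|/R^3\ge n^{1/4}$ of them. So at least half are regular. Each regular one yields a pivotal cube by Lemma \ref{plant}, and each cube arises from at most eight blocks.

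We bound the number of pivotal cubes from above by the method of \cite{akn,os}. Fix one tiling. We can decide $A$ by revealing at most $S$ of its cubes one after another: follow the construction of $V$, and stop as soon as the current set has more than $S$ sites. Let $Z$ be the sum of $\ind_{G\subseteq X}-q$ over the revealed cubes. The event that $A$ occurs and $G$ is not revealed is independent of $X\cap G$. Hence
$$q\,\prob(G\text{ is pivotal})=\expe\big[\ind_A(\ind_{G\subseteq X}-q)\big]
=\expe\big[\ind_A\ind_{G\text{ revealed}}(\ind_{G\subseteq X}-q)\big].$$
The sum of these quantities over the tiling is $\expe[Z\ind_A]$. Now $Z$ is the final value of a martingale with at most $S$ steps, each bounded by $1$. By Azuma's inequality,
$$\expe[Z\ind_A]\le S^{2/3}\prob(A)+Se^{-S^{1/3}/2}.$$
Since $R^3/q=n^{o(1)}$, comparing the two bounds gives
$$\prob\big(A_{x,S/2}\setminus(A_{x,S}\cup\cB)\big)\le S^{-1/4}\big(\prob(A_{x,S_0})+e^{-12L_2}\big).$$
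Let $W_x=A_{x,S_0}\setminus(F_x\cup\cB)$. Sum the last inequality over $S=2S_0,4S_0,\ldots$, and use $\prob(A_{x,S_0})\le\prob(W_x)+\prob(F_x\setminus\cB)+\prob(\cB)$. After rearranging,
$$\prob(W_x)\le Cn^{-1/8}\big(\prob(F_x\setminus\cB)+e^{-12L_2}\big).$$
Off $\cB$, the event $F_x$ implies by (G) that $Q$ is i.s. Also, off $\cB$ any two $R$-clusters in $Q'$ intersect, so $E_x$ holds for at most $CR^3$ sites $x$. Therefore
$$\sum_{x\in Q'}\prob(W_x)\le Cn^{-1/8}\big(R^3I+\ell^3e^{-12L_2}\big)=o(I).$$

Finally, suppose that $Q'$ contains a $\sqrt n$-cluster $K$, that $Q$ is not i.s., and that $\cB$ fails. Each $K_t$ has at most one component of diameter at least $R$. When this component first appears it is an $R$-cluster; let $x$ be one of its sites. At each later step it gains only sites within distance $R+1$ of itself. So $K\subseteq V$, and $W_x$ occurs. As $\prob(\cB)=o(I)$, the filling property follows.
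\end{pfof}

\section{The Critical Window}\label{sec-win}

In this section $n,\ell,\sigma,\rho$, cells and tiles refer to $k=2$, and $L=L_2$. Thus $\sigma=e^{-(2\lambda+o(1))/p}$. Theorem \ref{window} rests on the following differential inequality.

\begin{thm}\label{deriv}
Uniformly for $L^2\le j\le\exp(L^{2/3})$,
$$\frac{\partial}{\partial p}\log I^3(j,p)\ge\big(3\lambda\lambda_3-o(1)\big)\frac{L}{p^2}.$$
\end{thm}

\begin{pfof}{Theorem \ref{window}}
Write $N$ for the side of the cube, $\omega$ for the upper limit in the theorem, and $\Delta=\log[\log(1-\beta)/\log(1-\alpha)]$. By (\ref{hol}) and (B), $p_\beta(N)\to0$ as $N\to\infty$. Theorem \ref{law} gives
$$3\log L_3(p_\alpha)-3\log L_3(p_\beta)\to\Delta,$$
and $\log L_3(p)=\log N+O(1)$ on $[p_\alpha,p_\beta]$. By Theorem \ref{main}, on this interval $\lambda_3L\sim\log N$ and $p\sim\lambda/\log\log N$. Take $j=\exp\sqrt{\log N}$. Then $I^3(j,p)\sim(j/L_3)^3$ by Lemma \ref{box} with $k=3$. Integrating Theorem \ref{deriv} gives
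$$\Delta+o(1)\ge(p_\beta-p_\alpha)\,\frac{3-o(1)}{\lambda}\,\log N\,(\log\log N)^2.$$
Hence $\omega\le\lambda\Delta/3$.

Conversely, let $0<b<\Delta/3$ and $N_i=e^{bi}$. By Theorem \ref{law}, $p_\beta(N_{i+1})\ge p_\alpha(N_i)$ for large $i$. So successive windows overlap, and
$$\frac{\lambda+o(1)}{\log i}=p_\alpha(N_i)\le\sum_{l>i}\big(p_\beta(N_l)-p_\alpha(N_l)\big)
\le\sum_{l>i}\frac{\omega+o(1)}{bl(\log l)^2}=\frac{\omega+o(1)}{b\log i}.$$
Hence $\omega\ge\lambda b$. Let $b\to\Delta/3$.
\end{pfof}

Theorem \ref{deriv} reflects two facts. A seed carries at least about $2\lambda/p$ surplus occupied sites, and a three-dimensional nucleus carries at least about $\frac32\lambda_3L$ surplus seeds. Fix a small $\epsilon>0$ and then a large constant $A$. The {\bf surplus} of a square $W$ of side $3A/p$ is $|X\cap W|-p|W|$. A tile is {\bf rich} if it is seeded and contains such a square with surplus at least $(2\lambda-\epsilon)/p$.

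\begin{lemma}\label{rich}
If $A$ is large enough, a tile is seeded but not rich with probability $o(\sigma)$.
\end{lemma}

\begin{pf}
Let $E$ be the event that a given square $W$ of side $3A/p$ contains an $(A/p)$-cluster. In a seeded tile, $E$ holds for one of at most $\ell^2=e^{o(1/p)}$ squares. Put $\theta=A^{-3}$ and $p'=(1-\theta)p$.

On $E$, one of the $O(p^{-4})$ rectangles in $W$ with a side at least $A/p$ is i.s. From a segment of length $A/p$ in this rectangle, grow a square of side $A/p$. Then add rows and columns alternately, up to a square of side $j=e^{1/\sqrt p}$ containing $W$. Under $\prob_{p'}$, all the added segments contain occupied sites with probability at least $\exp(-CAe^{-A/2}/p)$, with $C$ absolute. By Lemma \ref{box}, $I^2(j,p')=e^{-(2\lambda+o(1))/p'}$. So the Harris inequality gives
$$\prob_{p'}(E)\le\exp\big[-\big(2\lambda(1+\theta)-e^{-A/3}\big)/p\big].$$
Consider a configuration on $W$ with $u$ occupied sites and surplus less than $(2\lambda-\epsilon)/p$. The logarithm of the ratio of its probabilities under $\prob_p$ and $\prob_{p'}$ is at most
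$$(\theta+\theta^2)u-\theta p(|W|-u)\le\big(\theta(2\lambda-\epsilon)+11\theta^2A^2\big)/p.$$
For large $A$ we have $\theta\epsilon>11\theta^2A^2+e^{-A/3}$. So $E$ occurs with such a surplus with $\prob_p$-probability at most $e^{-(2\lambda+c)/p}$. Sum over $W$.
\end{pf}

\begin{lemma}\label{cell}
Let $B$ be a cell, and let $S$ be the event that one of its tiles is rich. For every increasing event $E$ determined by $X\cap B$,
$$\cov(|X\cap B|,\ind_E)\ge\frac{2\lambda-2\epsilon}p\,\prob(E\cap S)\,\prob(E^c).$$
\end{lemma}

\begin{pf}
The left side is $v:=p(1-p)\frac d{dp}\prob_p(E)$. We use two standard bounds \cite[Section 2.5]{g}:
$$v\ge\prob(E)\prob(E^c),\qquad v\ge(1-p)\prob(E)\frac{\log\prob(E)}{\log p}.$$
Since $\prob(S)\le3\ell\sigma\le e^{-3/p}$, the first suffices if $\prob(E)\ge e^{-1/p}$. Otherwise the second gives $\prob(E)\le2vp\log(1/p)$.

Let $f$ be the maximum of $0$ and the surpluses of all squares of side $3A/p$ in $B$. There are $\exp O(p^{-1/5})$ such squares, so a Chernoff bound gives $\expe f\le p^{-2/3}$. The function $|X\cap B|-f$ is increasing. By the Harris inequality,
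$$v\ge\cov(f,\ind_E)\ge\frac{2\lambda-\epsilon}p\,\prob(E\cap S)-p^{-2/3}\prob(E),$$
and the last term is $o(v)$.
\end{pf}

\begin{pfof}{Theorem \ref{deriv}}
Let $H$ be the event that $Q^3(j)$ is i.s. By Lemma \ref{low}, $\prob(H)\ge e^{-(3\lambda_3+o(1))L}$. Let $\kappa$ be large in terms of $\epsilon$. Collect the plans of Theorem \ref{plans} for all cubes of side $5\kappa L$ that are made of cells and meet $Q^3(j)$. There are at most $\exp(2\kappa^{-10}L)$ plans. Conditionally on $H$, one of them is realized with probability $1-o(1)$.

For a plan $\cF$, put $z=\sum_{U\in\cF}\rho|U|\le126\kappa^3L$. Let $N'$ be the number of its tiles that are seeded. Let $N$ be the number of cells containing one of its tiles that is rich. The tiles of a plan are disjoint, and hence independent. Define
$$f:=\max_\cF\,(N-z)_+.$$
Each $N$ is a sum of independent indicators with mean at most $z$. So $\prob(N-z>L/\kappa)\le\exp(-c\kappa^{-5}L)$ with $c$ absolute. As $f$ is bounded by a power of $L$, it follows that $\expe f\le2L/\kappa$.

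We next show that $f$ is large on $H$. Put $\theta=\kappa^{-4}$ and $\tau=e^{-\theta}$. If $N'_U$ counts the seeded tiles in a region $U$ with $\nu$ tiles, then
\begin{align*}
\expe\big[\tau^{N'_U};N'_U\ge1\big]&=(1-\sigma+\tau\sigma)^\nu-(1-\sigma)^\nu\\
&\le(1+o(1))\exp\big[-(1-\tau)\rho|U|-g(\tau\rho|U|)\big].
\end{align*}
Multiply over the $O(L)$ regions, and use Markov's inequality and Theorem \ref{plans}(i). The probability that $\cF$ is realized and $N'\le z+(\frac32\lambda_3-\epsilon)L$ is at most
\begin{multline*}
\exp\Big[\theta(\tfrac32\lambda_3-\epsilon)L+\tfrac12\theta^2z-\big(3\lambda_3(1+\tfrac\theta2)-\kappa^{-10}\big)L+o(L)\Big]\\
\le\exp\big[-(3\lambda_3+\tfrac12\epsilon\kappa^{-4})L\big].
\end{multline*}
The sum of this over all plans is $o(\prob(H))$.

The difference $N'-N$ is a sum of independent contributions from the cells. Consider a cell containing $\nu\le3\ell$ tiles of the plan. Its contribution $\xi$ vanishes unless two of these tiles are seeded, or one is seeded but not rich. By Lemma \ref{rich}, $\expe e^{C\xi}=1+o(\nu\sigma)$ for each fixed $C$. So $\expe e^{C(N'-N)}=e^{o(L)}$, and it is negligible that $N'-N>\epsilon L$ for some plan. Thus, conditionally on $H$, we have $f\ge(\frac32\lambda_3-2\epsilon)L$ with probability $1-o(1)$. Hence
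\begin{equation}\label{covf}
\cov(f,\ind_H)\ge(\tfrac32\lambda_3-3\epsilon)L\,\prob(H).
\end{equation}

List the finitely many cells involved as $B_1,B_2,\ldots$, and let $Y$ be the total number of occupied sites in them. For a random variable $u$, let $u_i$ be its conditional expectation given the first $i$ cells. Then $\cov(u,\ind_H)=\sum_i\expe\cov_i(u_i,(\ind_H)_i)$, where $\cov_i$ is taken over $B_i$ with the earlier cells fixed.

As a function of $X\cap B_i$, the variable $(\ind_H)_i$ is an average of indicators of increasing events $E$. The variable $Y_i$ is a constant plus $|X\cap B_i|$. The variable $f_i$ is a constant plus a function $\psi$ with $0\le\psi\le\ind_S$, where $S$ is as in Lemma \ref{cell}. To see this, note that emptying $B_i$ lowers $f$ by at most $1$, and leaves it unchanged off $S$. Therefore $\cov_i(\psi,\ind_E)\le\prob(E\cap S)\prob(E^c)$. Lemma \ref{cell} now gives
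$$p(1-p)\frac{\partial}{\partial p}I^3(j,p)=\cov(Y,\ind_H)\ge\frac{2\lambda-2\epsilon}p\cov(f,\ind_H).$$
Combine this with (\ref{covf}) and let $\epsilon\to0$.
\end{pfof}

\section*{Open Problems}
\begin{itemize}
\item[(i)] Does every $k\ge4$ have the filling property? By Sections \ref{sec-cl}--\ref{sec-up}, this would give $\log L_d\sim\lambda_dL_{d-1}$ and the limit law of Theorem \ref{law} in every dimension. Our proof of Lemma \ref{plant} depends on the faces of a box being planar.
\item[(ii)] Is the upper limit in Theorem \ref{window} a limit? An upper bound matching Theorem \ref{deriv} would show this, and would give a Gumbel law for the density at which the cube first fills.
\item[(iii)] What is the order of $\log L_3-\lambda_3L_2$?
\end{itemize}

\end{document}
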